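\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathcal F}
\title{Tautly foliated hyperbolic 3-manifolds with no $\R$-covered foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $r$-surgery on the figure-eight knot admits an $\R$-covered foliation exactly when $r$ is an integer or $|r|<1$. The other surgeries are hyperbolic manifolds which have taut foliations, but no $\R$-covered ones. We also construct such manifolds with every first Betti number.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a taut foliation of a closed, orientable, aspherical 3-manifold $M$. In the universal cover its leaves become planes, and these planes are the points of a simply connected 1-manifold, the \emph{leaf space}, on which $\pi_1(M)$ acts. When the leaf space is Hausdorff it is a line, and $\F$ is \emph{$\R$-covered}. Otherwise it branches, either in just one of the two transverse directions or in both, and $\F$ has \emph{one-sided} or \emph{two-sided branching}. Our foliations need only be continuous in the transverse direction, and are not assumed to be transversely orientable.

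Brittenham [Br] found graph manifolds which have taut foliations but no $\R$-covered ones, using the way a foliation meets an incompressible torus. Whether a hyperbolic manifold can behave in this way was asked in [BNR, p.~466] and [Br, Question 6], and, for atoroidal manifolds, in [Ca3, Question 8.3]. The question is recorded as open in recent work of Zhao [Zh], who constructs $\R$-covered foliations on many Dehn fillings, including every transversely orientably and tautly foliated filling of certain cusped manifolds. The nearest negative results that we know of are the hyperbolic manifolds with no taut foliations at all [RSS], [CD], and Yu's theorem [Yu] that non-integral surgeries on the figure-eight knot carry no Anosov flows.

In this paper we answer the question, and examples turn out to be close at hand. Let $M(r)$, $r\in\mathbf Q$, be the result of $r$-surgery on the figure-eight knot. Every $M(r)$ has a transversely orientable taut foliation [Ga2], [Ro] and a left-orderable fundamental group [Zu], and $M(r)$ is hyperbolic whenever $r$ is not an integer [Th]. We prove (Theorem 8) that
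\begin{center}
\emph{$M(r)$ admits an $\R$-covered foliation if and only if $r\in\Z$ or $|r|<1$.}
\end{center}
The integer case is due to Fenley [Fe1]. For the excluded slopes, such as $r=3/2$, we show that every taut foliation has two-sided branching. Positive Betti number does not help: there are infinitely many hyperbolic manifolds with these same properties for each value of $b_1$ (Theorem 10).

In place of a torus we use the pseudo-Anosov flow which Calegari and Fenley attach to an $\R$-covered foliation. The leaf spaces of this flow are trees, and our main tool is a limit on how far two axes in such a tree can overlap. It is an analogue of the periodicity lemma of Fine and Wilf [FW], in a setting with no invariant metric. It forces the core of the surgery to represent a closed orbit, and a relation in the group then gives a contradiction. The study of these groups through non-isometric actions on trees goes back to Roberts, Shareshian and Stein [RSS], and the relation is the one used by Ito, Motegi and Teragaito [IMT] to find generalized torsion when $|r|\ge2$. Our foliations for $|r|<1$ are a variation on those of Roberts [Ro]. Zhao [Zh] earlier made foliations of this kind $\R$-covered, for monodromies which reverse the co-orientation of their invariant foliations; the figure-eight monodromy preserves it.

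\section{Long overlaps are not straight}

In this section $M$ is a closed orientable hyperbolic 3-manifold, and $G=\pi_1(M)$. If $\Phi$ is a pseudo-Anosov flow on $M$, the orbits of its lift to the universal cover form a plane $\mathcal O$. The group $G$ acts on $\mathcal O$, preserving a stable and an unstable singular foliation. A \emph{perfect fit} is a properly embedded, product foliated rectangle in $\mathcal O$ with one corner removed. We call a non-trivial element of $G$ \emph{periodic} if it fixes a point of $\mathcal O$, and \emph{free} otherwise. A periodic element is \emph{forward} or \emph{backward}, according to the direction in which it translates the orbit that it preserves.

We use the following theorem. The flow is constructed in [Ca1], [Fe3] in the first case and in [Ca2] in the second; the absence of perfect fits is [Fe4, Theorems G and H].

\begin{theorem}[Calegari, Fenley]
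Let $\F$ be a transversely oriented taut foliation of $M$ which is $\R$-covered, or branches only in the negative direction. Then $\F$ is transverse to a pseudo-Anosov flow without perfect fits, each of whose lifted orbits runs out the positive end of the leaf space in forward time.
\end{theorem}

In both cases any two upward rays in the leaf space eventually coincide, so $G$ acts on the germ of a line at $+\infty$. Write $g>g'$ if $g\tau>g'\tau$ for all sufficiently high leaves $\tau$. This is a strict partial order on $G$, invariant under multiplication on both sides. A forward element moves up every leaf that its orbit meets, and so
\begin{equation}\label{pos}
g>1\quad\text{for every forward element } g.
\end{equation}

For the rest of this section $\Phi$ is any pseudo-Anosov flow on $M$ without perfect fits. Let $T^s$ and $T^u$ be the spaces of stable and unstable leaves of $\mathcal O$. For a leaf $w$ of either foliation, let $\sigma(w)$ be the set of leaves of the other foliation which meet $w$. The following facts are standard; see [Fe2], [Fe4].

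\begin{itemize}
\item[(F1)] $T^s$ and $T^u$ are Hausdorff, and so are topological trees: two points $s,t$ are joined by a unique segment $[s,t]$. The set $\sigma(w)$ is a convex copy of $w$. It is a line unless $w$ is one of the countably many singular leaves.
\item[(F2)] A non-trivial element which fixes a leaf is periodic. A periodic element fixes exactly one point $o$ of $\mathcal O$, and no leaves except the two through $o$. If it is forward, it contracts the unstable leaf through $o$ and expands the stable leaf. It follows that non-trivial powers of a free element are free.
\item[(F3)] If $s\ne t$ are leaves of the same foliation, then $\sigma(s)\cap\sigma(t)$ is empty, a point, or a compact segment. (A non-compact end would give a perfect fit or an infinite product region, and the latter occurs only for suspension Anosov flows.)
\end{itemize}

An unstable leaf $v$ \emph{crosses} a segment $J\subset T^s$ if $J\subset\sigma(v)$. By convexity, it is enough that $v$ meet the two endpoints. We call $J$ \emph{straight} if some unstable leaf crosses it. Note that a non-singular leaf cannot meet three leaves which span a tripod.

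A free element $g$ has an \emph{axis} in each tree, a closed line along which it translates. We use the letter $A$ for axes in $T^s$ and $B$ for axes in $T^u$. A \emph{period} of $g$ is a segment $[w,gw]$ of its axis. We need two elementary facts, neither of which uses a metric (cf.\ [RSS]).

\begin{itemize}
\item[(A1)] For any point $w$, the path from $w$ to $gw$ meets the axis of $g$ in exactly one period, which it traverses in the direction of translation.
\item[(A2)] If $g$ and $h$ have disjoint axes, then the axis of $gh$ contains a period of each of them, along which $gh$ translates in the same direction as they do.
\end{itemize}
For (A2), let $w$ be the point of the axis of $g$ nearest to that of $h$. The $\langle gh\rangle$-translates of $[h^{-1}w,gw]$ fit together without backtracking, and so form the axis of $gh$.

\begin{lemma}\label{contract}
If $g\ne1$ maps a non-degenerate segment $J\subset T^s$ into itself, then $g$ is forward, and its invariant unstable leaf crosses $J$.
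\end{lemma}

\begin{proof}
The element $g$ fixes some $s\in J$; let $v$ be its invariant unstable leaf. Let $K$ be a non-degenerate half of $J$, cut at $s$. Then $g^2K\subset K$, and the segments $g^{2n}K$ shrink to $s$, since $g^2$ has no other fixed point. Each complementary region of the leaf $s$ contains a prong of $v$, so a short initial piece of $K$ lies in $\sigma(v)$. Therefore $g^{2n}K\subset\sigma(v)$ for large $n$, and so $K\subset\sigma(v)$. Since $g^2$ contracts this prong, $g$ is forward.
\end{proof}

\begin{lemma}\label{axis}
Let $c$ be free, with axes $A$ and $B$.

{\rm(a)} An unstable leaf which crosses a segment of $A$ longer than two periods lies on $B$.

{\rm(b)} No periodic element fixes an end of $A$.
\end{lemma}

\begin{proof}
(a) Choose a non-singular $w$ with $[w,c^2w]$ in the segment. If $v$ crosses the segment, then $v$, $c^{-1}v$ and $c^{-2}v$ all meet $w$. If $v$ were not on $B$, these three leaves would span a tripod.

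(b) Such an element $g$ would preserve the ray from its fixed point to that end. Lemma \ref{contract}, applied to $g^{\pm1}$ and the initial segments of the ray, shows that the ray lies in $\sigma(v)$ for an unstable leaf $v$. Then $\sigma(v)\cap\sigma(cv)$ contains a ray of $A$. Since $cv\ne v$, this contradicts (F3).
\end{proof}

We can now prove the lemma on which our obstructions rest.

\begin{lemma}\label{overlap}
Let $c_1,c_2$ be free, with axes $A_1,A_2$ in $T^s$. Suppose that both translate from $s$ towards $t$ along a segment $[s,t]\subset A_1\cap A_2$, that $s$ is an endpoint of $A_1\cap A_2$, and that in the order of this segment
\[
s<c_1^2s\le c_2^{-2}t<t\qquad\text{and}\qquad s<c_2^2s\le c_1^{-2}t<t .
\]
Then $[s,t]$ is not straight.
\end{lemma}

\begin{proof}
Suppose that $U=\sigma(s)\cap\sigma(t)$ is non-empty, and let $v\in U$. The leaves $v$, $c_2v$ and $c_2^{-1}v$ lie on the same axis $B_2$, by Lemma \ref{axis}(a). They cross $[s,t]$, $[c_2s,t]$ and $[s,c_2^{-1}t]$ respectively. Each of these segments is longer than two periods of $c_1$, so the three leaves lie on $B_1$ as well. By symmetry, the interval $B_1\cap B_2$ contains $v$, $c_1^{\pm1}v$ and $c_2^{\pm1}v$. Order this interval so that $c_1v>v$.

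Suppose first that $c_2$ translates along it in the opposite direction. By (F3) we may take $v$ to be the least point of $U$. The leaves $c_1^{-1}v$ and $c_2v$ are both less than $v$. The first meets $s$, the second meets $t$, and $v$ meets both. By convexity the greater of the two meets both $s$ and $t$, contradicting the choice of $v$.

So $c_1$ and $c_2$ translate in the same direction. Exchanging them if necessary, we may assume that $u=c_2^{-1}v$ satisfies $u\le c_1^{-1}v<v$. Both $u$ and $v$ cross $[s,c_2^{-1}t]$, which contains $c_1s$ and $c_2s$ in its interior. Choose a non-singular $w\in(s,t]$ so near to $s$ that this segment also contains $c_1w$ and $c_2w$. Then for $i=1,2$ the leaves $c_i^{-1}u$ and $c_i^{-1}v$ meet both $c_i^{-1}s$ and $w$. Since $u$ lies between them on $B_i$, we have
\[
[c_i^{-1}u,u]\subset\sigma(c_i^{-1}s)\cap\sigma(w),\qquad i=1,2 .
\]
These two segments lie in the line $\sigma(w)$. Both start at $u$ and point away from $v\in\sigma(w)$, so they share a non-degenerate segment, and hence a non-singular leaf. This leaf meets $c_1^{-1}s$, $c_2^{-1}s$ and $w$. But these span a tripod, because $A_1$ and $A_2$ part at $s$.
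\end{proof}

\section{Hyperbolic and taut, but not $\R$-covered}

The exterior $X$ of the figure-eight knot is a once-punctured torus bundle, with
\[
\pi_1(X)=\langle a,x,y \mid axa^{-1}=xy,\ \ aya^{-1}=yxy\rangle .
\]
Here $a$ is a meridian, and $\lambda=xyx^{-1}y^{-1}$ is a longitude, which commutes with $a$. The defining relations can be rewritten as the first two of the following identities, and the other two follow from these and the formula for $\lambda$:
\begin{equation}\label{rel}
x^{-1}ax=ya,\quad y^{-1}ay=ax,\quad xax^{-1}=y^{-1}\lambda^{-1}a,\quad yay^{-1}=ax^{-1}\lambda .
\end{equation}

The knot is amphichiral, so $M(r)\cong M(-r)$. Fix $r=p/q$ in lowest terms, with $p>0$ and $q\ge2$. Then $M=M(r)$ is hyperbolic, and $G=\pi_1(M)$ is obtained by adding the relation $a^p=\lambda^q$. The core of the surgery represents a non-trivial element $c$, with
\[
a=c^q,\qquad \lambda=c^p .
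\]
Put $h=a^{-1}x$. The first and third identities in \eqref{rel} give
\begin{equation}\label{clasp}
(h^{-1}ah)(hah^{-1})=\lambda^{-1}a^2=c^{2q-p}.
\end{equation}

\begin{proposition}\label{core}
If $q\ge2$, then $c$ is periodic for every pseudo-Anosov flow without perfect fits on $M(p/q)$.
\end{proposition}

\begin{proof}
Suppose that $c$ is free, with axis $A\subset T^s$, and let $C=\langle c\rangle$. We say that a pair of subgroups has \emph{type $x$} if it is conjugate to $\{C,xCx^{-1}\}$, and \emph{type $y$} if it is conjugate to $\{C,yCy^{-1}\}$. The \emph{overlap} of a pair is the intersection of its two axes in $T^s$. All overlaps of one type are translates of one another. For a conjugate $C_i$ of $C$, we write $A_i$ for its axis and $a_i$ for the $q$-th power of a generator, and we call a period of $a_i$ a \emph{long period} of $C_i$.

The identities \eqref{rel} tell us that
\begin{itemize}
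\item[$(*)$] if $\{C_1,C_2\}$ has one of the two types, then $\{C_2,a_1C_2a_1^{-1}\}$ has the other.
\end{itemize}
To see this, conjugate so that $C_1=C$ and $C_2=gCg^{-1}$, where $g$ is $x^{\pm1}$ or $y^{\pm1}$. For either choice of $a_1=a^{\pm1}$, the new pair is conjugate to $\{C,kCk^{-1}\}$ with $k=g^{-1}ag$. By \eqref{rel}, $k$ lies in $Cy^{\pm1}C$ in the first case and in $Cx^{\pm1}C$ in the second.

\smallskip
\emph{Step 1: every overlap is a compact segment, containing a long period of each member of its pair.}
Since $q\ge2$, the element $c^{2q-p}$ is non-trivial, and has axis $A$. If $A$ and $hA$ were disjoint, then by (A2) and \eqref{clasp} the axis $h^{-1}A$ of $h^{-1}ah=c^{2q-p}(ha^{-1}h^{-1})$ would meet $A$, which is absurd. So overlaps of type $x$ are non-empty.

Now suppose that the overlaps of one type are non-empty, and that $\{C_1,C_2\}$ has the other type. By $(*)$, $A_2$ meets $a_1A_2$, and so by (A1) it contains a long period of $C_1$. This gives the long periods for type $y$, and then for type $x$.

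Finally, by the first two identities in \eqref{rel}, the members of any pair generate $G$. If an overlap contained a ray, then all of $G$ would fix an end of an axis. This contradicts Lemma \ref{axis}(b), since the flow has closed orbits.

\smallskip
\emph{Step 2: some overlap is longer than a long period of one of its members.}
Suppose not, and consider the segments $I=A\cap xA$, $aI$, and $K=A\cap y^{-1}A$ of the line $A$. Each is exactly one long period of both members of its pair, so $I\cap aI$ is a point. By \eqref{rel} we have $y^{-1}A=(xax^{-1})A$ and $axA=(y^{-1}ay)A$, so
\[
I\cap K=I\cap(xax^{-1})I\qquad\text{and}\qquad aI\cap K=K\cap(y^{-1}ay)K
\]
are also points. But three non-degenerate segments of a line cannot meet pairwise in single points.

\smallskip
\emph{Step 3: the contradiction.}
Let $I=[s,t]=A_1\cap A_2$ be an overlap which is longer than a long period of $C_1$. Choose generators $c_1,c_2$ which translate from $s$ towards $t$, and let $a_i=c_i^q$. Since $A_2$ leaves $A_1$ at $s$ and at $t$,
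\begin{equation}\label{shrink}
A_2\cap a_1A_2=[a_1s,t],\qquad A_2\cap a_1^{-1}A_2=[s,a_1^{-1}t].
\end{equation}
By $(*)$ these are overlaps of the other type. Each contains a long period of $C_2$, so
\begin{equation}\label{ineq}
a_1s\le a_2^{-1}t,\qquad a_2s\le a_1^{-1}t .
\end{equation}
Because $q\ge2$, Lemma \ref{overlap} applies, and $I$ is not straight. So by Lemma \ref{contract} no non-trivial element maps $I$ into itself. We will now find one that does.

The computation \eqref{shrink} shows that an overlap which is longer than a long period of one of its members properly contains an overlap of the other type. If this applied to the overlaps in \eqref{shrink}, then $I$ would properly contain a translate of itself. So it does not, and \eqref{ineq} consists of equalities: $t=a_1a_2s=a_2a_1s$. The segment $I$ is now longer than a long period of either group, and the two indices play symmetric roles. We may therefore assume that $a_2s\le a_1s$. Then $I$ is at most two long periods of $C_1$, and at least two long periods of $C_2$.

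By $(*)$, the three pairs
\[
\{C_1,a_2^{-1}C_1a_2\},\qquad \{C_2,a_1^{-1}C_2a_1\},\qquad \{a_1C_2a_1^{-1},C_2\}
\]
have the same type, and $a_1$ conjugates the second to the third. Their overlaps are $[s,a_1s]$, $[s,a_2s]$ and $[a_2^{-1}t,t]$. So some $g$ conjugates $C_1$ to $C_2$, and carries the first of these segments onto the second or the third. Then $gI\subset A_2$ is at most two long periods of $C_2$, and its endpoint $gs$ lies in the $\langle a_2\rangle$-orbit of $s$ or of $t$. Hence some $a_2^jgI$ lies in $[s,a_2^2s]$ or in $[a_2^{-2}t,t]$, and both of these lie in $I$. The element $a_2^jg$ is non-trivial, since it takes $A_1$ to $A_2$. This is the contradiction we wanted.
\end{proof}

Now suppose in addition that $p>q$, and that $M$ has a transversely oriented taut foliation which is $\R$-covered or has one-sided branching. We choose the transverse orientation so that Theorem 1 applies. By Proposition \ref{core} and \eqref{pos}, either $c>1$ or $c<1$. The two cases differ only in the direction of the inequalities, so assume $c>1$. Both factors on the left of \eqref{clasp} are then greater than $1$. Each is therefore less than their product $c^{2q-p}$, which is less than $c^q=a$:
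\[
h^{-1}ah<a,\qquad hah^{-1}<a .
\]
Conjugating the second inequality gives $a<h^{-1}ah$, which contradicts the first.

An $\R$-covered foliation of a hyperbolic manifold is taut [Br, Corollary 4], and a foliation with one-sided branching is transversely orientable. So it only remains to consider an $\R$-covered foliation which is not transversely orientable. The elements $x$ and $y$ lie in the commutator subgroup, and so preserve the orientation of the leaf space $\R$. Then $a$ must reverse it; let $0$ be the fixed point of $a$. The fixed point of an orientation-reversing homeomorphism $f$ of $\R$ has the same sign as $f(0)$. Applied to $x^{-1}ax=ya$, this says that $x(0)$ and $y(0)$ have opposite signs, or both vanish. Applied to $y^{-1}ay=ax$, it says that they have the same sign. So both vanish, and $G$ preserves a leaf. But the group of a closed aspherical 3-manifold cannot act freely and properly discontinuously on a plane. We have proved:

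\begin{theorem}\label{none}
If $r$ is not an integer and $|r|>1$, then the hyperbolic manifold $M(r)$ admits no $\R$-covered foliation. It admits taut foliations, and all of them have two-sided branching. \qed
\end{theorem}

\section{The $\R$-covered surgeries}

When $r$ is an integer, $M(r)$ carries an Anosov flow whose stable foliation is $\R$-covered [Fe1]. In this section we treat $0<|r|<1$. We will shear the fibration of $X$ along a sequence of arcs, whose directions turn all the way around once in each period of the monodromy.

Let $\Sigma$ be the torus $\R^2/\Z^2$ with the origin blown up to the circle of directions there, and let $\varphi=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Then $X$ is the quotient of $\Sigma\times\R$ by $(z,\tau)\mapsto(\varphi z,\tau+4)$. The longitude is $\partial\Sigma$, and the meridian is the image of the vertical line over an eigendirection $\xi_0\in\partial\Sigma$. Define vectors $e_i$, $i\in\Z$, by
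\[
e_0=(1,0),\quad e_1=(0,1),\quad e_2=(-1,0),\quad e_3=(-1,-1),\quad e_{i+4}=\varphi e_i .
\]
Then $\det(e_i,e_{i+1})=1$ for all $i$. So the segment from $0$ to $e_i$ gives an oriented, properly embedded arc $\gamma_i$ in $\Sigma$, disjoint from $\gamma_{i+1}$.

For a direction $\xi$, let $\epsilon_i(\xi)$ be the sign of $\det(e_i,\xi)$. For $\xi_0=((1+\sqrt5)/2,1)$ these signs repeat with period four, and $\epsilon_0,\dots,\epsilon_3$ are $+,-,-,+$. Thus the $e_i$ wind infinitely often around the origin as $i\to\pm\infty$, in steps of less than $\pi$. It follows that for every $\xi$, both signs occur among the $\epsilon_i(\xi)$ for arbitrarily large positive and negative $i$.

Fix $\kappa>1$. Consider the measure on $[i-1,i+1]$ with densities $(\kappa,1)$ on its lower and upper halves, and the measure with densities $(1,\kappa)$. Let $f_i$ be the increasing homeomorphism of $[i-1,i+1]$ which carries the first to the second. It moves every interior point up. Cut $\Sigma\times\R$, with its horizontal foliation, along the walls $\gamma_i\times[i-1,i+1]$. Reglue so that crossing $\gamma_i$ from right to left takes the height $\tau$ to $f_i(\tau)$. Different walls meet only at heights where both gluing maps are the identity, and each $f_i$ is isotopic to the identity. So we get a new foliation of $\Sigma\times\R$, transverse to the vertical lines. It descends to a foliation $\F_\kappa$ of $X$.

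We first find the slope of $\F_\kappa$ on $\partial X$. On the vertical line over $\xi\in\partial\Sigma$, put the measure whose density on $(i,i+1)$ is
\[
\kappa^{(\epsilon_i(\xi)-\epsilon_{i+1}(\xi))/2}.
\]
At the end $\xi=e_i$ of $\gamma_i$ we have $\epsilon_{i-1}=+$ and $\epsilon_{i+1}=-$. The densities on $[i-1,i+1]$ are then $(\kappa,1)$ on the right of the wall and $(1,\kappa)$ on the left. At the end $\xi=-e_i$ they are $(1,\kappa^{-1})$ on the right and $(\kappa^{-1},1)$ on the left. In both cases $f_i$ carries the one measure to the other. So $\F_\kappa|\partial X$ has an invariant transverse measure with full support and no atoms, and is therefore linear.

The meridian has measure $\kappa+2+\kappa^{-1}$. To measure the longitude, go counterclockwise around $\partial\Sigma$ at height $0$. We cross the wall over $\gamma_0$ twice. At $e_0$ the leaf jumps up by measure $\kappa-1$, and at $-e_0$ it jumps down by measure $1-\kappa^{-1}$. So the boundary slope has absolute value
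\[
\frac{\kappa-2+\kappa^{-1}}{\kappa+2+\kappa^{-1}}=\Bigl(\frac{\kappa-1}{\kappa+1}\Bigr)^2 ,
\]
which takes every value in $(0,1)$. Since $M(r)\cong M(-r)$, we may assume that $\kappa$ has been chosen to give the slope $r$. The boundary leaves are then circles, and capping them with disks gives a foliation $\F$ of $M(r)$.

Next we show that no leaf escapes to infinite height over a straight segment $\delta$ in $\Sigma$, even one which ends on $\partial\Sigma$. If $\delta$ has direction $\xi$, then all of its crossings with $\gamma_i$ go from right to left when $\epsilon_i(\xi)=+$, and from left to right when $\epsilon_i(\xi)=-$. Only the gluing map $f_i$ moves the height $i$. So a path in a leaf, lying over $\delta$, cannot rise past any $i$ with $\epsilon_i(\xi)=-$, or fall past any $i$ with $\epsilon_i(\xi)=+$. It therefore stays within a bounded range of heights, meets finitely many walls, and continues over the whole of $\delta$.

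Lifting radial segments now trivializes the foliation over every convex set in the interior of $\Sigma$, so the foliation is a flat $\R$-bundle there. The lift of $\F_\kappa$ to the universal cover of $X$ consequently has leaf space $\R$. Every vertical line, including those in the boundary, meets each leaf exactly once.

The filling curve preserves every leaf in one of the boundary planes, and so acts trivially on this leaf space. So does its normal closure. The map to $\R$ therefore descends to the preimage of $X$ in the universal cover of $M(r)$, and it extends over the capping disks. The extension is locally a transverse coordinate, and the preimage of each point is a single leaf. This gives us:

\begin{proposition}\label{small}
If $0<|r|<1$, then $M(r)$ admits a transversely orientable $\R$-covered foliation. \qed
\end{proposition}

Putting this together with Theorem \ref{none} and the integer case, we obtain:

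\begin{theorem}
For $r\in\mathbf Q$, the manifold $M(r)$ admits an $\R$-covered foliation if and only if $r\in\Z$ or $|r|<1$. \qed
\end{theorem}

\section{Examples with positive Betti number}

Lemma \ref{overlap} also gives an obstruction which involves only one relation, and this relation can be built into many manifolds. It is reminiscent of the theorem of Lyndon and Sch\"utzenberger [LS] on products of three powers in a free group.

\begin{proposition}\label{pants}
Let $M$ be a closed orientable hyperbolic 3-manifold with a transversely oriented taut foliation which is $\R$-covered or has one-sided branching. If $c_1,c_2,c_3$ are conjugates of a non-trivial element $c\in\pi_1(M)$, and $k\ge16$, then $c_1^kc_2^kc_3^k\ne1$.
\end{proposition}

\begin{proof}
Suppose that the product is trivial, and take the flow given by Theorem 1. Neither $c>1$ nor $c<1$ is possible. So $c$ is free, by \eqref{pos}, and it fixes a sequence of leaves $\tau_n$ running out the positive end. Fix a non-principal ultrafilter, and write $g\preceq g'$ if $g\tau_n\le g'\tau_n$ for almost all $n$. This is a left-invariant total preorder on $\pi_1(M)$, in which $gc$ is equivalent to $g$, and $g\succ1$ for every forward $g$.

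Write $c_i=h_ich_i^{-1}$, with axes $A_i$ and $B_i$, and let $A$ and $B$ be the axes of $c$. By permuting the relation cyclically, and inverting it if necessary (which replaces $c$ by $c^{-1}$), we may assume that $h_1\preceq h_2\preceq h_3$. We say that two elements are \emph{opposed} along a segment of $T^s$ if it lies on both of their axes, and they translate along it in opposite directions.

\smallskip
\emph{Claim 1: if $c_i$ and $c_j$ are opposed along eight periods of one of them, then every segment of six periods in $A$ is straight, and $B_i\cap B_j\ne\emptyset$.}
After conjugating, the two elements are $c$ and $h^{-1}ch$, and $h$ maps a segment $J\subset A$ of eight periods into $A$, reversing its direction. Multiplying $h$ on the left by a power of $c$, we can arrange that either $hJ\subset J$, or $J\cap hJ$ contains seven periods. In both cases $h$ fixes a point $s$ of $J\cap hJ$; let $v$ be its invariant unstable leaf.

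In the first case $v$ crosses $J$, by Lemma \ref{contract}. In the second, let $K$ be a non-degenerate half of $J\cap hJ$, cut at $s$. Then $hK$ and $h^{-1}K$ are segments of $A$ which start at $s$ on the same side, so one contains the other. By Lemma \ref{contract}, applied to $h^{\pm2}$, the leaf $v$ crosses one of them, and so it crosses $K$. Thus in both cases $v$ crosses seven periods of $A$, and these contain a translate of any segment of six periods. By Lemma \ref{axis}(a), $v=h^{-1}v$ lies in $B\cap h^{-1}B$.

\smallskip
\emph{Claim 2: if $h_i\preceq h_j$, then $c_i$ and $c_j$ are not opposed along eight periods of $c_i$.}
Suppose that they are. After conjugating, they are $c$ and $hch^{-1}$, with $h\succeq1$. Let $c'=hc^{-1}h^{-1}$, which translates along $I=A\cap hA$ in the same direction as $c$. We cannot have $I=A$, for then $h$ would reverse $A$, and $h^2$ would be a periodic element fixing its ends. So, inverting both $c$ and $c'$ if necessary, $I$ has an initial point $s$. Put $t=c^6s\in I$.

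Every segment $J\subset I$ of two periods of $c$ is longer than a period of $c'$. For otherwise $h^{-1}J$ is at most one period of $c$, and some $g=c^mh^{-1}$ maps $J$ into itself, reversing its direction. By Lemma \ref{contract} $g$ is forward, so $1\prec c^mh^{-1}$. Multiplying on the left by $hc^{-m}$ gives $h\prec1$, a contradiction. It follows that $c'^2s\le c^4s=c^{-2}t$ and $c^2s\le c'^{-2}t$. So $[s,t]$ is not straight, by Lemma \ref{overlap}, and this contradicts Claim 1.

\smallskip
Now suppose that $A_2$ and $A_3$ have a common point $w$. The element $c_1^{-k}=c_2^kc_3^k$ takes $c_3^{-k}w$ to $c_2^kw$. By (A1), the path between these points contains $k$ periods of $c_1^{-1}$, traversed in their own direction. This path consists of a segment of $A_3$, traversed in the direction of $c_3$, followed by a segment of $A_2$, traversed in the direction of $c_2$. So $c_1$ is opposed to $c_2$ or to $c_3$ along eight of its own periods, contrary to Claim 2.

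Therefore $A_2\cap A_3=\emptyset$. By (A2), $c_1$ and $c_2$ are opposed along $k$ periods of $c_2$, and so $B_1\cap B_2\ne\emptyset$ by Claim 1. Now reverse both the flow and the preorder. This exchanges $T^s$ with $T^u$, forward elements are again positive, and $h_3$ becomes the least of the $h_i$. The previous paragraph, applied to $c_3^{-k}=c_1^kc_2^k$, gives a contradiction.
\end{proof}

To build examples, fix $n\ge1$, and let $Y$ be the connected sum of $n$ copies of $S^1\times S^2$. Remove two open balls from $Y$, and join the two boundary spheres by three parallel arcs. By a theorem of Myers [My, Theorem 1.1], the arcs can be homotoped, rel endpoints, so that their exterior is irreducible, $\partial$-irreducible, atoroidal and anannular. Glue the spheres together so that the arcs close up to a single knot in $Y\#(S^1\times S^2)$.

The exterior $E$ of this knot is obtained from the exterior of the arcs by identifying two incompressible pairs of pants, whose complement in the boundary consists of incompressible annuli. So $E$ has the same four properties [My, Lemma 2.1], and is hyperbolic by Thurston's theorem. It contains a pair of pants $P$ whose boundary consists of three coherently oriented meridians. Hence a product of three conjugates of the meridian $\mu$ is trivial, and the conjugating loops lie in $P\cup\partial E$.

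Choose a longitude $\ell$, and let $N_k$ be the filling of $E$ in which $\mu=\ell^k$, where $k\ge17$ is odd. For all large $k$ this manifold is hyperbolic, and the class $c$ of its core $\ell$ is non-trivial; infinitely many distinct manifolds arise in this way [Th]. In homology $3\mu=0$, and in $Y\#(S^1\times S^2)$ the curve $\ell$ is three times the class $\theta$ of the new handle. So $b_1(N_k)=n$. Therefore $N_k$ has a transversely orientable taut foliation [Ga1] and a left-orderable fundamental group [BRW].

The group $\pi_1(N_k)$ has a relation $c_1^kc_2^kc_3^k=1$ among conjugates of $c$. This relation also holds in every double cover, with conjugating elements in the cover. For a homomorphism $\pi_1(N_k)\to\Z/2$ kills $\mu$, since $3\mu=0$, and then kills $\ell$, since $k$ is odd. So it factors through $H_1(Y\#(S^1\times S^2))$ and kills $\theta$, and hence kills every loop in $P\cup\partial E$.

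We can therefore apply Proposition \ref{pants} to $N_k$, or to the double cover in which a given foliation becomes transversely orientable. Together with Theorem \ref{none}, which covers the case $n=0$, this gives:

\begin{theorem}
For every $n\ge0$ there are infinitely many closed orientable hyperbolic 3-manifolds with first Betti number $n$ which have left-orderable fundamental group and admit transversely orientable taut foliations, but admit no $\R$-covered foliation. Every taut foliation of these manifolds has two-sided branching. \qed
\end{theorem}

\section{Concluding remarks}

By Agol's theorem [Ag], each of our examples is finitely covered by a surface bundle. So, as with the graph manifolds of [Br], an $\R$-covered foliation appears in a finite cover.

None of our examples is an integer homology sphere. The surgeries $M(1/n)$ all fall on the $\R$-covered side of Theorem 8, and we have not been able to settle:

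\begin{question}
Is there a hyperbolic integer homology sphere with a taut foliation, but no $\R$-covered foliation?
\end{question}

Our arguments do not rule out flows without perfect fits; they only prevent such a flow from satisfying \eqref{pos}. Indeed, the manifolds of Theorem \ref{none} carry such flows, obtained by surgery on the suspension of $\varphi$. So it is natural to ask:

\begin{question}
Does every closed hyperbolic 3-manifold with a taut foliation carry a pseudo-Anosov flow without perfect fits?
\end{question}

Finally, the proof of Proposition \ref{core} used the identities \eqref{rel}, which are special to one knot.

\begin{question}
For which hyperbolic knots in $S^3$ do all sufficiently large non-integral surgeries fail to admit $\R$-covered foliations?
\end{question}

\end{document}
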